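\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{subclaim}[thm]{Subclaim}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\ii{\mathbf{i}}
\def\ee{\mathbf{e}}

\title{Thresholds for perfect tilings in random and randomly perturbed graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Balogh, Treglown and Wagner determined how many random edges must be added to an $n$-vertex graph of minimum degree $\alpha n$ to create a perfect $H$-tiling, provided that $0<\alpha<1/|H|$, and they asked what happens for larger $\alpha$. Later work answered this for cliques and cycles. We determine the threshold for \emph{every} graph $H$ and all but finitely many $\alpha\in(0,1)$. It is given by an explicit formula which reflects three obstructions: space, covering and divisibility. Our method also settles the case $\alpha=0$, and so proves the conjecture of Johansson, Kahn and Vu on the threshold for a perfect $H$-tiling in $G_{n,p}$. The main new tool is a lemma that transfers greedy absorbing arguments to random graphs, with the optimal power of $\log n$.
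\end{abstract}
\begin{center}MSC2020: 05C35, 05C70, 05C80.\end{center}

\section{Introduction}
There are two classical reasons for a graph to contain a given spanning subgraph: its minimum degree may be large, or it may be random and not too sparse. Bohman, Frieze and Martin~\cite{bfm} proposed studying the two together. One takes an arbitrary graph $G$ on $[n]$ with $\delta(G)\geq\alpha n$, adds the edges of the binomial random graph $G_{n,p}$, and asks for which $p$ the union asymptotically almost surely (a.a.s.) contains the subgraph. They showed, for instance, that $p=C(\alpha)/n$ suffices for a Hamilton cycle whenever $\alpha>0$.

This paper concerns the trade-off between $\alpha$ and $p$ for perfect tilings. By an \emph{$H$-tiling} we mean a set of pairwise vertex-disjoint copies of $H$, and we call it \emph{perfect} if no vertex of the host graph is left out. Throughout, $H$ is a fixed graph with $h$ vertices and at least one edge, and $n$ is a multiple of $h$.

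\subsection{Perfect tilings in dense graphs and in random graphs}
The case $p=0$ is well understood. Hajnal and Szemer\'edi~\cite{hs} found the minimum degree that forces a perfect clique tiling. For general $H$, Koml\'os~\cite{komlos} dealt with almost perfect tilings, and K\"uhn and Osthus~\cite{ko} with perfect ones.

To discuss the case $\alpha=0$ we need some parameters. For a graph $F$ let
$$d^*(F):=\max_{J\subseteq F,\ |J|\geq2}\frac{e(J)}{|J|-1}\qquad\text{and}\qquad m(F):=\max_{J\subseteq F,\ |J|\geq1}\frac{e(J)}{|J|}.$$
Given $d>0$, call a graph $J$ \emph{$d$-critical} if $|J|\geq2$ and $e(J)/(|J|-1)=d^*(J)=d$. If $d^*(F)\leq d$ and $v\in V(F)$, let $s_d(v,F)$ be the least number of edges in a $d$-critical subgraph of $F$ containing $v$. We set $s_d(v,F):=\infty$ if there is no such subgraph or if $d=0$. Our conventions are that $(\log n)^{1/\infty}=1$ and $n^{-1/0}=0$. Finally, let
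$$s(H):=\max_{v\in V(H)}s_{d^*(H)}(v,H).$$
The graph $H$ is \emph{vertex-balanced} if $s(H)<\infty$, and \emph{strictly balanced} if its only $d^*(H)$-critical subgraph is $H$ itself.

Johansson, Kahn and Vu~\cite{jkv} conjectured that the threshold for a perfect $H$-tiling in $G_{n,p}$ is always $n^{-1/d^*(H)}(\log n)^{1/s(H)}$. They proved this for strictly balanced $H$. For such graphs even the sharp threshold is now known; see Riordan~\cite{riordan} and Burghart, Heckel, Kaufmann, M\"uller and Pasch~\cite{bhkmp}. Gerke and McDowell~\cite{gm} proved the conjecture for graphs that are not vertex-balanced. To our knowledge, the general vertex-balanced case has remained open. We prove the full conjecture.

\begin{thm}\label{jkvthm}
For every $H$ there is a $C=C(H)$ such that the following hold.
\begin{itemize}
\item[(i)] If $p\geq Cn^{-1/d^*(H)}(\log n)^{1/s(H)}$, then a.a.s.\ $G_{n,p}$ has a perfect $H$-tiling.
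\item[(ii)] If $p=o(n^{-1/d^*(H)}(\log n)^{1/s(H)})$, then a.a.s.\ it has none.
\end{itemize}
\end{thm}
The new statement is (i); part (ii) is known (see~\cite{jkv}).

\subsection{Perfect tilings in randomly perturbed graphs}
Our starting point is the following result.

\begin{thm}[Balogh, Treglown and Wagner~\cite{btw}]\label{btwthm}
For every $H$ and $\alpha>0$ there is a $C$ such that $G\cup G_{n,p}$ a.a.s.\ has a perfect $H$-tiling whenever $\delta(G)\geq\alpha n$ and $p\geq Cn^{-1/d^*(H)}$.
\end{thm}

Nenadov and Pehova~\cite{np} gave a second proof. The bound on $p$ is optimal for $\alpha<1/h$, and the authors of~\cite{btw} asked for the right bound when $\alpha$ is larger. Han, Morris and Treglown~\cite{hmt} showed that for $H=K_h$ the threshold is $n^{-2/t}$ when $1-t/h<\alpha<1-(t-1)/h$ and $2\leq t\leq h$. The endpoints of these intervals behave differently. They were settled by B\"ottcher, Parczyk, Sgueglia and Skokan~\cite{bpss1}, by Antoniuk, Kam\v{c}ev and Reiher~\cite{akr}, and by Antoniuk, Kam\v{c}ev, Reiher and Tukara~\cite{akrt}. Cycles were treated in~\cite{bpss2}. We answer the question for an arbitrary graph $H$.

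Let $T$ be a graph and $\tau:V(H)\to V(T)$ any map. Write $H_\tau$ for the spanning subgraph of $H$ formed by the edges $uw$ with $\tau(u)\tau(w)\notin E(T)$. These are the edges that $G_{n,p}$ must supply if $H$ is placed in a blow-up of $T$ according to $\tau$. Let $\ii(\tau):=(|\tau^{-1}(i)|)_{i\in V(T)}$, and let $\ee_i$ denote the $i$th unit vector. Given $0<\alpha<1$, put
$$r:=\left\lceil\frac1{1-\alpha}\right\rceil\qquad\text{and}\qquad\sigma:=1-(r-1)(1-\alpha),$$
so that $r\geq2$ and $0<\sigma\leq1-\alpha$. We identify $V(K_r)$ with $[r]$, and define three parameters.

\begin{itemize}
\item \emph{Space.} Let $d=d(H,\alpha)$ be the minimum of $d^*(H_\tau)$ over all $\tau:V(H)\to V(K_r)$ with $|\tau^{-1}(r)|<\sigma h$.
\item \emph{Covering.} Let $s=s(H,\alpha)$ be the maximum of $s_d(v,H_\tau)$ over all $v\in V(H)$ and all $\tau:V(H)\to V(K_r)$ with $d^*(H_\tau)\leq d$.
\item \emph{Divisibility.} Let $\mu(H,T)$ be the least $x\geq0$ such that every $\ee_i-\ee_j$ with $i,j\in V(T)$ is an integer combination of the vectors $\ii(\tau)$ with $\tau:V(H)\to V(T)$ and $m(H_\tau)\leq x$. Put $c_a:=a/(a-1)$ for $2\leq a\leq h$, and $c_{h+1}:=1$. Let $\mathcal T$ consist of $K_r$ and all disjoint unions $K_a\sqcup K_b$ with $2\leq a,b\leq h+1$ and $\alpha(c_a+c_b)\leq1$. Set $\mu=\mu(H,\alpha):=\max_{T\in\mathcal T}\mu(H,T)$.
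\end{itemize}
All three can be found by a finite computation. Our main result says that the threshold is
$$\hat p(H,\alpha):=\max\left\{n^{-1/d}(\log n)^{1/s},\ n^{-1/\mu}\right\}.$$

\begin{thm}\label{mainthm}
For every $H$ and $0<\alpha<1$ there is a $C=C(H,\alpha)$ such that the following hold.
\begin{itemize}
\item[(i)] Suppose that $p\geq Cn^{-1/d}(\log n)^{1/s}$ and, if $\mu>0$, that $pn^{1/\mu}\to\infty$. If $G$ is an $n$-vertex graph with $\delta(G)\geq\alpha n$, then a.a.s.\ $G\cup G_{n,p}$ has a perfect $H$-tiling.
\item[(ii)] Suppose that $\hat p(H,\alpha)>0$ and $p=o(\hat p(H,\alpha))$. For every $\alpha'<\alpha$ there are $n$-vertex graphs $G$ with $\delta(G)\geq\alpha'n$ such that a.a.s.\ $G\cup G_{n,p}$ has no perfect $H$-tiling.
\end{itemize}
\end{thm}

If $\alpha>1-1/h$, then $r>h$ and injective maps show that $d=\mu=0$. For smaller $\alpha$ the parameters depend only on $r$, $\lceil\sigma h\rceil$ and $\mathcal T$, which change at finitely many points. Away from these points we may apply (ii) with a slightly larger $\alpha$, and obtain the following.

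\begin{cor}\label{cor}
For every $H$ and all but finitely many $\alpha\in(0,1)$, Theorem~\ref{mainthm}(ii) holds with $\alpha'=\alpha$. Thus $\hat p(H,\alpha)$ is the threshold for a perfect $H$-tiling in randomly perturbed graphs of minimum degree at least $\alpha n$.
\end{cor}

At the exceptional points we do not determine the threshold under the exact condition $\delta(G)\geq\alpha n$. The results for cliques~\cite{akr,akrt} show that it can differ polynomially from the thresholds on both sides.

Theorem~\ref{mainthm} contains Theorem~\ref{btwthm}. Indeed, $\mu\leq m(H)<d^*(H)$ and $d\leq d^*(H)$. Moreover, if $d=d^*(H)$ then $s=\infty$, because we may give $v$ a colour of its own. The next two examples show behaviour that does not occur for cliques.

First let $H$ be $K_5$ minus an edge, and let $2/5<\alpha<1/2$. Splitting $V(H)$ into an edge and an induced path on three vertices gives $d=1$ and $\mu(H,K_2)<1$. The other members of $\mathcal T$ have $a,b\geq4$, so moving one vertex of a proper $4$-colouring shows that $\mu<1$. Every neighbourhood in $H$ contains a triangle, so $s=1$. Hence the threshold is $(\log n)/n$, and the logarithm is needed on a whole interval of values of $\alpha$.

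Next let $H=K_{2,4}$ and $1/3<\alpha<1/2$, so that $d=0$. Moving a vertex of degree two in a proper $2$-colouring gives $\mu\leq2/3$. Every edge cut of $H$ contains a path with two edges, so $\mu(H,K_7\sqcup K_7)\geq2/3$. Hence the threshold is $n^{-3/2}$, and it is due to divisibility alone.

\subsection{Notation}
An \emph{embedding} of $F$ in $G$ is an injection $V(F)\to V(G)$ taking edges to edges. A \emph{$p$-random subset} of a set contains each element independently with probability $p$. We write $\|\mathbf w\|$ for the sum of the coordinates of $\mathbf w$. In a hierarchy of constants, $a\ll b$ means that $a$ is sufficiently small in terms of $b$ and everything to its right. We always take $n$ to be large.

Section~\ref{secex} contains the lower bounds and a sketch of the upper bounds. Sections~\ref{secreg} and~\ref{sectools} collect tools. In Section~\ref{secgame} we prove the transference lemma and deduce Theorem~\ref{jkvthm}, and in Section~\ref{secproof} we prove Theorem~\ref{mainthm}.

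\section{Extremal examples and overview of the proof}\label{secex}
\subsection{Extremal examples}
We shall use the following concentration estimate both here and in Section~\ref{secgame}. In this subsection \emph{critical} means $d$-critical with at most $h$ vertices.

\begin{lemma}\label{var}
Fix $d>0$ and let $p\leq n^{-1/d+o(1)}$. Let $X$ be a real function of graphs on $[n]$. Suppose that, for all $\Gamma$ and $e\in E(\Gamma)$, the difference $|X(\Gamma)-X(\Gamma-e)|$ is at most a constant times the number of pairs $(J,J')$ of (possibly equal) critical subgraphs of $\Gamma$ with $e\in E(J)$ and $V(J)\cap V(J')\neq\emptyset$. Then a.a.s.\ $X(G_{n,p})$ is within $n^{2/3}$ of its mean.
\end{lemma}
\begin{proof}
Let $\Gamma=G_{n,p}$. The Efron--Stein inequality (see~\cite{blm}) gives
$$\operatorname{Var}X\leq\mathbb E\sum_{e\in E(\Gamma)}(X(\Gamma)-X(\Gamma-e))^2.$$
Up to a constant, this is at most the expected number of subgraphs $J_1\cup\dots\cup J_4$ of $\Gamma$ in which each $J_i$ is critical and, for $i>1$, meets an earlier one. If $e(A)\geq d(|A|-1)$ and a critical graph $J$ meets $A$, then $e(A\cap J)\leq d(|A\cap J|-1)$, and so $e(A\cup J)\geq d(|A\cup J|-1)$. Hence each such union $A$ has $n^{|A|}p^{e(A)}\leq n^{1+o(1)}$. Now apply Chebyshev's inequality.
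\end{proof}

We now prove Theorem~\ref{mainthm}(ii). We may assume that $\alpha'$ is so close to $\alpha$ that $\sigma':=1-(r-1)(1-\alpha')$ lies in $(0,\sigma)$.

\medskip\noindent\textbf{Space.}
Suppose that $d>0$ and $p=o(n^{-1/d})$. Let $G$ be the complete $r$-partite graph whose first $r-1$ classes have size $\lfloor(1-\alpha')n\rfloor$. The last class has size $\sigma'n+O(1)$, and $\delta(G)\geq\alpha'n$. Each copy of $H$ in $G\cup G_{n,p}$ defines a map $\tau:V(H)\to V(K_r)$, and its subgraph $H_\tau$ lies in $G_{n,p}$.

If $d^*(H_\tau)<d$, then the copy has at least $\sigma h$ vertices in the last class. So a perfect tiling has at least $(1-\sigma'/\sigma)n/h-O(1)$ tiles with $d^*(H_\tau)\geq d$. However, the expected number of subgraphs $J\subseteq G_{n,p}$ with $2\leq|J|\leq h$ and $e(J)\geq d(|J|-1)$ is $o(n)$. Thus a.a.s.\ there is no perfect tiling.

\medskip\noindent\textbf{Covering.}
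Suppose that $s<\infty$ and $p=\lambda n^{-1/d}$, where $\lambda^s=o(\log n)$. By monotonicity we may assume that $\lambda\geq1$. Take the same graph $G$. Call a vertex \emph{lonely} if it lies in no critical subgraph of $G_{n,p}$ with at most $s$ edges. By Harris's inequality, each vertex is lonely with probability at least $\exp(-O(\lambda^s))=n^{-o(1)}$. By Lemma~\ref{var}, a.a.s.\ there are $n^{1-o(1)}$ lonely vertices.

By the definition of $s$, a tile covering a lonely vertex has $d^*(H_\tau)>d$. It therefore contains some $J\subseteq G_{n,p}$ with $e(J)>d(|J|-1)$. By Markov's inequality there are a.a.s.\ only $n^{1-\Omega(1)}$ such subgraphs with at most $h$ vertices. So again there is no perfect tiling.

With $G$ empty, these two arguments also prove Theorem~\ref{jkvthm}(ii).

\medskip\noindent\textbf{Divisibility.}
Suppose that $\mu>0$ and $p=o(n^{-1/\mu})$. Then a.a.s.\ every subgraph $J\subseteq G_{n,p}$ with at most $h$ vertices has $m(J)<\mu$. Choose $T\in\mathcal T$ with $\mu(H,T)=\mu$, and let $\Lambda$ be the group generated by the vectors $\ii(\tau)$ with $m(H_\tau)<\mu$. Some $\ee_i-\ee_j$ lies outside $\Lambda$.

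If $T=K_r$, let $G$ be a balanced blow-up of $T$. If $T=K_a\sqcup K_b$, take balanced blow-ups of the two cliques, with orders in the ratio $c_a:c_b$; for a clique of order $h+1$, also add all edges inside its classes. By moving one vertex from class $j$ to class $i$ if necessary, we ensure that the vector of class sizes is not in $\Lambda$. In all cases $\delta(G)\geq\alpha n-O(1)$.

Consider a copy of $H$ in $G\cup G_{n,p}$, and let $\tau$ record the classes of its vertices. Obtain $\tau'$ from $\tau$ by redistributing the vertices injectively within each clique whose classes were filled in. Then $H_{\tau'}$ lies in $G_{n,p}$, so $\ii(\tau')\in\Lambda$. Injective maps into $K_{h+1}$ show that all differences of unit vectors within such a clique lie in $\Lambda$. Hence $\ii(\tau)\in\Lambda$ for every copy, and there is no perfect tiling. This completes the proof of Theorem~\ref{mainthm}(ii).

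\subsection{Overview of the proofs of Theorems~\ref{jkvthm} and~\ref{mainthm}}
Let $F=H_\tau$ and $v$ attain the maximum in the definition of $s$. At our density every vertex of $G_{n,p}$ can play the role of $v$ in a copy of $F$, but it may be unable to play any other role. We therefore build a tiling in which prescribed vertices only ever play $v$, while the rest of each tile is chosen freely from a dense family of options. Montgomery's robustly matchable bipartite graphs~\cite{mont}, which were applied to perturbed tilings in~\cite{np,hmt}, make such a greedy construction possible. Lemma~\ref{game} says that any construction of this kind can be realised in $G_{n,p}$.

To prove that lemma, we make the free choices at random. The outcome is a spread distribution, so the theorem of Frankston, Kahn, Narayanan and Park~\cite{fknp} finds a tiling within a random sample of $O(n\log n)$ potential tiles. We then place this sample inside $G_{n,p}$ by Riordan's coupling method~\cite{riordan}. These two tools were combined for strictly balanced graphs in~\cite{psss,kmp}.

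For general $F$ no such coupling exists, since $G_{n,p}$ may have only $o(n\log n)$ copies of a critical subgraph of $F-v$. Our remedy is to expose the copies of these subgraphs first, and to sample only tiles assembled from them. After these subgraphs are contracted (an operation also used in~\cite{gm}), every remaining critical structure contains $v$. This is what the coupling needs.

In the perturbed setting, tiles of two further kinds are used. Tiles coming from the definition of $d$ cover most of the vertices, and boundedly many tiles coming from the definition of $\mu$ correct the divisibility.

\section{The Regularity lemma}\label{secreg}
The \emph{density} of a pair $(A,B)$ of disjoint vertex sets is $e(A,B)/(|A||B|)$. The pair is \emph{$\eps$-regular} if its density changes by less than $\eps$ on passing to any subsets of sizes at least $\eps|A|$ and $\eps|B|$. Suppose that $(A,B)$ is $\eps$-regular with density at least $\rho\geq2\eps$, and that $B'\subseteq B$ has size at least $\eps|B|$. Then all but at most $\eps|A|$ vertices of $A$ have at least $\rho|B'|/2$ neighbours in $B'$. We use the following standard form of Szemer\'edi's lemma~\cite{sz} (see~\cite{ks}).

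\begin{lemma}\label{reg}
For every $\eps>0$ there is a $k_1$ such that the following holds for all $0<\rho<\alpha<1$ and large $n$. Every $n$-vertex graph $G$ with $\delta(G)\geq\alpha n$ has a vertex partition $V_0,V_1,\dots,V_k$ such that:
\begin{itemize}
\item[(i)] $k\leq k_1$, $|V_0|\leq\eps n$ and $|V_1|=\dots=|V_k|=:L$;
\item[(ii)] the graph $R$ on $[k]$, in which $ij$ is an edge if $(V_i,V_j)$ is $\eps$-regular with density at least $\rho$, has $\delta(R)\geq(\alpha-\rho-2\eps)k$.
\end{itemize}
\end{lemma}
We call $V_1,\dots,V_k$ the \emph{clusters} and $R$ the \emph{reduced graph}. A subset of a cluster is \emph{large} if it has at least $\sqrt\eps L$ vertices.

\begin{lemma}\label{count}
In this setting, let $\eta\ll1/k_1\ll\eps\ll\rho,1/h$. Let $H'\subseteq H$ and $\tau:V(H')\to V(R)$, and let $U_j\subseteq V_j$ be large for each $j$ in the image of $\tau$. Then at least $\eta n^{|H'|}$ injections $\phi$ satisfy $\phi(u)\in U_{\tau(u)}$ for all $u\in V(H')$ and map $E(H')\setminus E(H'_\tau)$ into $E(G)$.
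\end{lemma}
\begin{proof}
Embed the vertices one at a time, each time keeping at least a $\rho/2$ fraction of the candidates for every later vertex. Candidate sets always have size at least $(\rho/2)^h\sqrt\eps L$, and at most $h\eps L+h$ candidates are unsuitable. So each step offers at least $\eps L$ choices.
\end{proof}

\section{Some useful results}\label{sectools}
\subsection{Fractional and integer tilings of the reduced graph}
The first lemma is a weighted fractional version of Koml\'os's theorem~\cite{komlos}. For the approach to that theorem by duality, see~\cite{hhp}.

\begin{lemma}\label{frac}
Let $\tau_0:V(H)\to V(K_r)$ satisfy $|\tau_0^{-1}(r)|=\sigma_0h$, and put $\beta:=(1-\sigma_0)/(r-1)$. Let $R$ be a graph with non-negative vertex weights $\mathbf w$. Suppose that $V(R)\setminus N_R(i)$ has weight less than $\beta\|\mathbf w\|$ for every vertex $i$. Then $\mathbf w$ is a non-negative combination of the vectors $\ii(\tau)$ with $\tau:V(H)\to V(R)$ and $H_\tau=H_{\tau_0}$.
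\end{lemma}
\begin{proof}
Let $\mathbf y$ satisfy $\mathbf y\cdot\ii(\tau)\geq0$ for all these $\tau$. By Farkas's lemma it suffices to show that $\mathbf y\cdot\mathbf w\geq0$. Order $V(R)$ by increasing $y_i$. For $j=1,\dots,r$, let $x_j$ be the first vertex adjacent to all of $x_1,\dots,x_{j-1}$; it exists because $(r-1)\beta\leq1$. The vertices before $x_j$ have weight at most $(j-1)\beta\|\mathbf w\|$. Therefore
$$\mathbf y\cdot\mathbf w\geq\|\mathbf w\|\left(\beta y_{x_1}+\dots+\beta y_{x_{r-1}}+\sigma_0y_{x_r}\right).$$
Send colour $r$ of $\tau_0$ to $x_r$, and the other colours to $x_1,\dots,x_{r-1}$ by a uniformly random bijection. The bracket is the expectation of $\mathbf y\cdot\ii(\tau)/h$ for the resulting map $\tau$, so it is non-negative.
\end{proof}

Following Keevash and Mycroft~\cite{km}, we treat divisibility by means of lattices of vectors $\ii(\tau)$.

\begin{lemma}\label{lattice}
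Let $\gamma>0$ be small in terms of $H$ and $\alpha$, and let $R$ be a graph on $[k]$ with $\delta(R)\geq(\alpha-\gamma)k$. Then every $\mathbf z\in\mathbb Z^k$ with $h\mid\|\mathbf z\|$ is an integer combination of the vectors $\ii(\tau)$ with $\tau:V(H)\to V(R)$ and $m(H_\tau)\leq\mu(H,\alpha)$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the group generated by these vectors. Each generator has coordinate sum $h$, so it suffices to show that $\ee_i-\ee_j\in\Lambda$ for all $i,j$. This holds whenever $i$ and $j$ lie in a common copy of some $T\in\mathcal T$ in $R$. As $(r-1)(1-\alpha+\gamma)<1$, every edge of $R$ extends to a $K_r$. This deals with all pairs $i,j$ in the same component.

Now take two components. Let $a,b\geq2$ be their clique numbers, replaced by $h+1$ if they are larger than that. By Tur\'an's theorem the components have at least $c_a\delta(R)$ and $c_b\delta(R)$ vertices, so $(\alpha-\gamma)(c_a+c_b)\leq1$. There are finitely many pairs $(a,b)$ and $\gamma$ is small, so $\alpha(c_a+c_b)\leq1$. Hence $K_a\sqcup K_b\in\mathcal T$, and $\Lambda$ contains a difference of unit vectors between the two components.
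\end{proof}

\subsection{Robustly matchable bipartite graphs}
\begin{lemma}[Montgomery~\cite{mont}]\label{template}
Let $M$ be sufficiently large and $0\leq j\leq M$. There is a bipartite graph of maximum degree at most $100$ with classes $S$ and $Y\sqcup Z$, where $|S|=3M$, $|Y|=2M$ and $|Z|=M+j$, which has a perfect matching between $S$ and $Y\cup Z'$ for every $M$-set $Z'\subseteq Z$.
\end{lemma}
The case $j=M$ is~\cite[Lemma 10.7]{mont}, and the other cases follow by deleting vertices of $Z$. We call such a graph an \emph{$(M,j)$-template}, and write $A_y$ for the neighbourhood of $y\in S$.

\subsection{Random graphs and random sets}
\begin{lemma}\label{janson}
Let $J$ be a graph with at most $h$ vertices and at least one edge, and let $\mathcal K$ be a family of at least $\eta n^{|J|}$ injections $V(J)\to[n]$. Put $\Psi:=\min\{n^{|J'|}p^{e(J')}:J'\subseteq J,\ e(J')>0\}$. With probability at least $1-\exp(-c\eta^2\Psi)$, where $c=c(h)>0$, at least $\eta n^{|J|}p^{e(J)}/2$ members of $\mathcal K$ are embeddings in $G_{n,p}$.
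\end{lemma}
This is Janson's inequality~\cite[Theorem 2.14]{jlr}, since the expected number of ordered pairs of embeddings sharing an edge is $O(n^{2|J|}p^{2e(J)}/\Psi)$. Note that $\Psi\geq\lambda n$ if $d^*(J)\leq d$ and $p\geq\lambda n^{-1/d}$ with $\lambda\geq1$. Also $\Psi\to\infty$ if $m(J)\leq\mu$ and $pn^{1/\mu}\to\infty$.

A random subset $\mathcal M$ of a finite set $\mathcal X$ is \emph{$q$-spread} if $\mathbb P(\mathcal A\subseteq\mathcal M)\leq q^{|\mathcal A|}$ for all $\mathcal A\subseteq\mathcal X$. The next statement is the binomial form of~\cite[Theorem 1.6]{fknp}; see Section~2 of that paper.

\begin{thm}[Frankston, Kahn, Narayanan and Park~\cite{fknp}]\label{spread}
There is an absolute constant $K_0$ with the following property. If $\mathcal M$ is $q$-spread and always has at most $n$ elements, and $K_0q\log n\leq\pi\leq1$, then a $\pi$-random subset of $\mathcal X$ contains a possible value of $\mathcal M$ with probability $1-o(1)$ as $n\to\infty$.
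\end{thm}

Finally, we need an abstract version of Riordan's coupling~\cite[Theorem 18]{riordan}, and we follow his argument. Let $(\Omega_x)_{x\in\mathcal X}$ be a finite family of non-empty subsets of a finite set $\Omega$, and let $0<p,\pi<1$. For $\mathcal A\subseteq\mathcal X$ put $\Omega_{\mathcal A}:=\bigcup_{y\in\mathcal A}\Omega_y$ and
\begin{equation}\label{Phi}
\Phi(x,\mathcal A):=\pi\sum_{y\in\mathcal X:\ \Omega_y\cap\Omega_x\neq\emptyset}p^{-|\Omega_y\cap\Omega_{\mathcal A}|}.
\end{equation}

\begin{lemma}\label{couple}
A $\pi$-random set $\mathcal S\subseteq\mathcal X$ and a $p$-random set $W\subseteq\Omega$ can be coupled so that $\Omega_x\subseteq W$ for every $x\in\mathcal S$ with $\Phi(x,\mathcal S)\leq1/4$.
\end{lemma}
\begin{proof}
Take $W$ together with independent uniform variables $\xi_x\in[0,1]$. We go through $\mathcal X$ in order, accepting or rejecting each element. The \emph{history} is the list of decisions made so far. Suppose that we have reached $x$, and that $\mathcal A$ is the set of accepted elements. If $\Phi(x,\mathcal A\cup\{x\})>1/4$, accept $x$ precisely when $\xi_x\leq\pi$. Otherwise we \emph{test} $x$: we accept it precisely when $\Omega_x\subseteq W$ and $\xi_x\leq\theta_x$, where
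$$\theta_x:=\pi/\mathbb P(\Omega_x\subseteq W\mid\text{history}).$$
We show by induction that $\theta_x\leq2\pi p^{-|\Omega_x|}$. The term $y=x$ in (\ref{Phi}) then gives $\theta_x\leq1/2$. So each element is accepted with conditional probability exactly $\pi$, and the final accepted set $\mathcal S$ is $\pi$-random. Since $\Phi(x,\cdot)$ is increasing, every $x\in\mathcal S$ with $\Phi(x,\mathcal S)\leq1/4$ was tested, which gives the lemma.

Fix the history before a test of $x$; this fixes all earlier $\theta_y$. Let $P\subseteq\Omega_{\mathcal A}$ be the union of the sets $\Omega_y$ over the tested and accepted $y$. We work in the product space obtained by conditioning on $P\subseteq W$. Apart from conditions on irrelevant variables $\xi_y$, the history says that the event $B_y:=\{\Omega_y\subseteq W,\ \xi_y\leq\theta_y\}$ fails for every tested and rejected $y$.

Let $D_1$ be the event that $B_y$ fails for all such $y$ with $\Omega_y\cap\Omega_x\neq\emptyset$, and $D_0$ the event that it fails for the others. The event $A:=\{\Omega_x\subseteq W\}$ is independent of $D_0$. By Harris's inequality, $\mathbb P(B_y\mid A\cap D_0)\leq\mathbb P(B_y\mid A)$. Hence, summing over the $y$ involved in $D_1$,
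$$\mathbb P(A\mid D_0\cap D_1)\geq\mathbb P(A)\,\mathbb P(D_1\mid A\cap D_0)\geq p^{|\Omega_x|}\Big(1-\sum_y\theta_y\,p^{|\Omega_y\setminus(P\cup\Omega_x)|}\Big).$$
By induction the sum is at most $2\Phi(x,\mathcal A\cup\{x\})\leq1/2$, as required.
\end{proof}

\section{A transference lemma and proof of Theorem~\ref{jkvthm}}\label{secgame}
Fix a graph $F$ on $h$ vertices and a vertex $v\in V(F)$. A \emph{stub} is an injection $\psi:V(F)\setminus\{v\}\to[n]$. We write $(x,\psi)$ for its extension that sends $v$ to $x$. An \emph{$\eta$-game} is specified by:
\begin{itemize}
\item a collection $\mathfrak K$ of at most $2^{hn}$ families of stubs, each of size at least $\eta n^{h-1}$;
\item a collection of \emph{winning sets}, each consisting of at most $n$ injections $V(F)\to[n]$.
\end{itemize}
In each round a player, Builder, names a non-empty set $A\subseteq[n]$ and a family $\mathcal K\in\mathfrak K$, and her opponent replies with a stub $\psi\in\mathcal K$. No vertex may be named in more than $100$ rounds. When Builder decides to stop, she selects from each round one map $(x,\psi)$ with $x\in A$. She wins if the selected maps form a winning set. Note that the game does not involve a random graph.

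\begin{lemma}\label{game}
Let $d\geq d^*(F)$, $s:=s_d(v,F)$ and $0<\eta<1$. There is a $C$ such that the following holds for $p\geq Cn^{-1/d}(\log n)^{1/s}$. If Builder has a winning strategy in an $\eta$-game, then a.a.s.\ some winning set consists entirely of embeddings of $F$ in $G_{n,p}$.
\end{lemma}

\subsection{Proof of Lemma~\ref{game}}
We may assume that $F$ has an edge, so $d\geq1$. Choose $1/C\ll1/K\ll1/B\ll\eta,1/h$, and set
$$\lambda:=C(\log n)^{1/s}\qquad\text{and}\qquad p:=\lambda n^{-1/d}.$$
It is enough to find the winning set in $G_{n,2h^2p}$. All estimates below are uniform over games, and constants implicit in $O(\cdot)$ do not depend on $C$.

Write $e(U):=e(F[U])$. Every non-empty $U\subseteq V(F)$ has $e(U)\leq d(|U|-1)$. Call $U$ \emph{tight} if equality holds; thus singletons are tight. Since $e(U\cup U')+e(U\cap U')\geq e(U)+e(U')$, the union and the intersection of two intersecting tight sets are tight. So the maximal tight subsets $T_1,\dots,T_t$ of $V(F)\setminus\{v\}$ partition that set. We call these sets, together with $T_0:=\{v\}$, the \emph{cells}. Each non-empty subset $Y$ of a cell lies in a unique smallest tight set $\overline Y$, which is contained in that cell.

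Let $F_0$ be the spanning subgraph of $F$ formed by the edges inside cells. Contracting the cells gives a loopless multigraph $F_1$ on $\{0,\dots,t\}$, whose edges we identify with $E(F)\setminus E(F_0)$. As the cells are tight and $T_1,\dots,T_t$ are maximal, $F_1$ has the following property.
\begin{itemize}
\item[$(*)$] Every set $I$ of at least two vertices spans at most $d(|I|-1)$ edges of $F_1$, and if equality holds then $0\in I$.
\end{itemize}
Put
$$N_a:=n^{|T_a|}p^{e(T_a)}=n\lambda^{e(T_a)}\qquad\text{and}\qquad N:=N_1\cdots N_t=n^{h-1}p^{e(F_0)}=n^{t+o(1)}.$$
We first expose a copy $G_0$ of $G_{n,p}$, which will supply the edges of $F_0$.

\begin{claim}\label{cells}
A.a.s.\ there are sets $\mathcal D_a$ of embeddings of $F[T_a]$ in $G_0$, for $0\leq a\leq t$, with $\mathcal D_0=[n]$ and such that:
\begin{itemize}
\item[(i)] $N_a/2\leq|\mathcal D_a|\leq2N_a$;
\item[(ii)] for $\emptyset\neq Y\subseteq T_a$, each map $Y\to[n]$ extends to at most $B\lambda^{e(T_a)-e(\overline Y)}$ members of $\mathcal D_a$;
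\item[(iii)] each $\mathcal K\in\mathfrak K$ has at least $\eta N/4$ members in $\mathcal D:=\mathcal D_1\times\dots\times\mathcal D_t$.
\end{itemize}
\end{claim}
\begin{proof}
Let $\mathcal E_a$ be the set of all embeddings of $F[T_a]$ in $G_0$. Call $\psi\in\mathcal E_a$ \emph{crowded} if, for some non-empty $Y\subseteq T_a$, more than $B\lambda^{e(T_a)-e(\overline Y)}$ members of $\mathcal E_a$ agree with $\psi$ on $Y$. Let $\mathcal D_a$ consist of the embeddings that are not crowded. Then (ii) holds, and $\mathcal D_a=\mathcal E_a$ if $|T_a|=1$.

Let $|T_a|\geq2$, and condition on $\psi\in\mathcal E_a$. Classify the embeddings $\psi'$ agreeing with $\psi$ on $Y$ according to the set $U\supseteq Y$ of vertices that $\psi'$ sends into the image of $\psi$. For a given $U$, their expected number is
$$O\big(n^{|T_a|-|U|}p^{e(T_a)-e(U)}\big)=O\big(\lambda^{e(T_a)-e(U)}n^{e(U)/d-(|U|-1)}\big).$$
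This is $o(1)$ unless $U$ is tight, in which case $U\supseteq\overline Y$. By Markov's inequality, $\psi$ is crowded with conditional probability at most $c(h)/B\leq\eta/(6h)$.

The graph $F[T_a]$ is $d$-critical. Deleting an edge $e$ affects only those embeddings that meet an embedding using $e$. So Lemma~\ref{var} applies both to $|\mathcal E_a|$ and to $|\mathcal E_a\setminus\mathcal D_a|$. Hence a.a.s.\ $|\mathcal E_a|=(1+o(1))N_a$ and $|\mathcal E_a\setminus\mathcal D_a|\leq\eta N_a/(5h)$, which gives (i).

As $\lambda\geq C$, Lemma~\ref{janson} and a union bound show that a.a.s.\ every $\mathcal K\in\mathfrak K$ has at least $\eta N/2$ members in $\mathcal E_1\times\dots\times\mathcal E_t$. (This is trivial if $F_0$ has no edges.) At most $(1+o(1))\eta N/5$ of these lie outside $\mathcal D$, so (iii) holds.
\end{proof}

Fix such a $G_0$. We regard the members of $\mathcal X:=\mathcal D_0\times\mathcal D$ as maps $V(F)\to[n]$, not necessarily injective. Let $\mathcal S$ be a $\pi$-random subset of $\mathcal X$, where $\pi:=K(\log n)/N$.

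\begin{claim}\label{win}
A.a.s.\ $\mathcal S$ contains a winning set.
\end{claim}
\begin{proof}
Let Builder follow her strategy against an opponent who always replies with a uniformly random member of $\mathcal K\cap\mathcal D$. The result is a random winning set $\mathcal M\subseteq\mathcal X$.

Fix distinct $\phi_1,\dots,\phi_j\in\mathcal X$. If they all lie in $\mathcal M$, then for some $g_1,\dots,g_j\in[100]$, each $\phi_i$ is selected from the round in which $\phi_i(v)$ is named for the $g_i$th time. These $j$ rounds must be distinct. For fixed $g_1,\dots,g_j$, each of them can be recognised before the reply is made, and the required reply has conditional probability at most $4/(\eta N)$. Thus $\mathcal M$ is $(400/(\eta N))$-spread, and Theorem~\ref{spread} applies.
\end{proof}

If $F_1$ has no edges we are done, so assume that it has one. To place $\mathcal S$ inside a random graph, we need to know that it is locally sparse. The \emph{parts} of $\omega\in\mathcal X$ are the pairs $(\omega,a)$ with $0\leq a\leq t$. Two parts $(\omega,a)$ and $(\omega',a')$ are \emph{close} if the image of some member of $\mathcal D_0\cup\dots\cup\mathcal D_t$ meets both $\omega(T_a)$ and $\omega'(T_{a'})$. For $\mathcal A\subseteq\mathcal X$, let $P(\mathcal A)$ be the graph on the parts of members of $\mathcal A$ in which close parts are adjacent.

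\begin{claim}\label{sparse}
A.a.s.\ $\mathcal S$ has the following properties:
\begin{itemize}
\item[(i)] each $x\in[n]$ lies in the images of $O(\log n)$ members of $\mathcal S$;
\item[(ii)] if $\mathcal A\subseteq\mathcal S$ and $|\mathcal A|\leq h^2$, then every forest in $P(\mathcal A)$ has at most $|\mathcal A|$ edges.
\end{itemize}
\end{claim}
\begin{proof}
By Claim~\ref{cells}(ii) with $|Y|=1$, each $x$ lies in the images of $O(N_a/n)=n^{o(1)}$ members of $\mathcal D_a$, and hence of $O(N)$ members of $\mathcal X$. So (i) follows from Chernoff's bound.

For (ii), choose $j\leq h^2$ members of $\mathcal X$ independently and uniformly. Their restrictions to the cells are independent. Given one restriction, another is close to it with probability at most $n^{-1+o(1)}$. So a given forest with $j+1$ edges appears with probability at most $n^{-j-1+o(1)}$. As $\pi|\mathcal X|=n^{1+o(1)}$, the expected number of sets $\mathcal A\subseteq\mathcal S$ violating (ii) is at most $n^{-1+o(1)}$.
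\end{proof}

Orient the edges of $F$ arbitrarily. We shall apply Lemma~\ref{couple} with
$$\Omega:=E(F_1)\times[n]^2\qquad\text{and}\qquad\Omega_\phi:=\{(uw,\phi(u),\phi(w)):uw\in E(F)\setminus E(F_0)\}.$$

\begin{claim}\label{tame}
If $\mathcal S$ has the properties in Claim~\ref{sparse}, then $\Phi(\phi,\mathcal S)\leq1/4$ for all $\phi\in\mathcal S$.
\end{claim}
\begin{proof}
For $\psi\in\mathcal X$ and $e\in E(F_1)$, a \emph{witness} is a member of $\mathcal S$ that agrees with $\psi$ on both ends of $e$ in $F$. Let $J(\psi)$ be the set of edges having a witness, so that $|\Omega_\psi\cap\Omega_{\mathcal S}|=|J(\psi)|$. Fix $J\subseteq E(F_1)$ and $e_0\in J$. Let $\mathcal Y$ be the set of $\psi\in\mathcal X$ for which $J(\psi)=J$ and $\phi$ is a witness for $e_0$. There are $O(1)$ pairs $(J,e_0)$, so it suffices to prove that
\begin{equation}\label{goal}
\pi|\mathcal Y|p^{-|J|}=O(1/C)+o(1).
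\end{equation}

View $J$ as a multigraph on $\{0,\dots,t\}$, and let $c$ be its number of components. We can specify $\psi\in\mathcal Y$ one cell at a time. There are $n^{o(1)}$ choices on a cell incident with $e_0$, and $n^{1+o(1)}$ choices on the first cell of each other component. By Claims~\ref{sparse}(i) and~\ref{cells}(ii), there are $n^{o(1)}$ choices on any cell joined in $J$ to an earlier one. Hence $|\mathcal Y|\leq n^{c-1+o(1)}$, and
$$\pi|\mathcal Y|p^{-|J|}\leq n^{|J|/d-(t+1-c)+o(1)}.$$
So (\ref{goal}) holds unless $|J|\geq d(t+1-c)$, which we now assume.

Let $J_1,\dots,J_b$ be the blocks of $J$ other than isolated vertices, with $e_0\in J_1$, and let $I_1,\dots,I_b$ be their vertex sets. The blocks partition the edges of $J$, and $\sum_i(|I_i|-1)=t+1-c$. Any two edges of a block lie on a common cycle, where two parallel edges count as a cycle. By $(*)$, each block has $|J_i|=d(|I_i|-1)$ and $0\in I_i$. Thus any two blocks meet exactly in $0$, and $|J|=d(|I|-1)$ for $I:=\bigcup_iI_i$.

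Let $Y\subseteq V(F)$ be the set of ends of edges of $J$, and let $Y_a:=Y\cap T_a$ for $a\in I$. The set $U_i:=\bigcup_{a\in I_i}\overline{Y_a}$ spans at least
$$|J_i|+\sum_{a\in I_i}e(\overline{Y_a})=d(|U_i|-1)$$
edges of $F$, and therefore exactly this many. So $F[U_i]$ is a $d$-critical graph containing $v$. It follows that $s<\infty$ and $e(U_i)\geq s$. Summing over $i$, and using $e(\overline{Y_0})=0$, we get
\begin{equation}\label{bs}
|J|+\sum_{a\in I}e(\overline{Y_a})\geq bs.
\end{equation}
By Claim~\ref{cells}, a given map $Y\to[n]$ extends to at most
$$\prod_{a\in I}\frac{BN_a}{n\lambda^{e(\overline{Y_a})}}\prod_{a\notin I}2N_a\stackrel{(\ref{bs})}{=}O\big(Nn^{1-|I|}\lambda^{|J|-bs}\big)=O\big(Np^{|J|}\lambda^{-bs}\big)$$
members of $\mathcal X$. These contribute $O(\lambda^{-bs}\log n)$ to the left side of (\ref{goal}). Since $\lambda^s\geq C\log n$, it remains to show that the members of $\mathcal Y$ have only $O((\log n)^{b-1})$ different restrictions to $Y$.

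For each $\psi\in\mathcal Y$ and $e\in J$ fix a witness $\omega_\psi(e)$, with $\omega_\psi(e_0)=\phi$. The function $\omega_\psi$ determines $\psi$ on $Y$.

\begin{subclaim}\label{sub}
Let $i\in[b]$ and $\chi\in\mathcal S$. At most two distinct sets of the form $\omega_\psi(J_i)$, with $\psi\in\mathcal Y$, contain $\chi$.
\end{subclaim}
\begin{proof}
Suppose that $\mathcal A=\omega_\psi(J_i)$ and $\mathcal A'=\omega_{\psi'}(J_i)$ both contain $\chi$ and both differ from $\{\chi\}$. We show that $\mathcal A=\mathcal A'$. Put $j:=|\mathcal A\cup\mathcal A'|\leq h^2$. Define a bipartite multigraph $\mathcal G$ between $\mathcal A\cup\mathcal A'$ and the set of components of $P(\mathcal A\cup\mathcal A')$, in which each part $(\omega,a)$ is an edge joining $\omega$ to the component containing that part. Then $\mathcal G$ has $j(t+1)$ edges. By Claim~\ref{sparse}(ii) it has at least $j+(j(t+1)-j)=j(t+1)$ vertices.

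If $e,e'\in J_i$ are both incident with $a$, then the parts $(\omega_\psi(e),a)$ and $(\omega_\psi(e'),a)$ are equal or close, because $\psi(T_a)$ meets both images. The same holds for $\psi'$. Since $J_i$ is connected and $\chi\in\mathcal A\cap\mathcal A'$, it follows that $\mathcal G$ is connected. So $\mathcal G$ has at most one cycle.

Take any two distinct members of $\mathcal A$, and a cycle in $J_i$ on which $\omega_\psi$ takes both values. Cut this cycle into maximal paths on which $\omega_\psi$ is constant. Let $\omega_1,\dots,\omega_g$ be the successive values, and let $a_l$ be the vertex at which $\omega_l$ changes to $\omega_{l+1}$, with indices modulo $g$. The $a_l$ are distinct, so
$$(\omega_1,a_1),\ (\omega_2,a_1),\ (\omega_2,a_2),\ \dots,\ (\omega_g,a_g),\ (\omega_1,a_g)$$
are distinct edges forming a closed walk in $\mathcal G$. This walk must be the unique cycle of $\mathcal G$. As the two members of $\mathcal A$ were arbitrary, $\mathcal A$ is exactly the set of members of $\mathcal S$ on that cycle. The same is true of $\mathcal A'$.
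\end{proof}

By Subclaim~\ref{sub}, the value of $\omega_\psi$ on one edge of a block leaves $O(1)$ possibilities for $\omega_\psi$ on the whole block. So there are $O(1)$ possibilities on $J_1$, and each determines $\psi(v)$. Every other block has an edge at $v$, and by Claim~\ref{sparse}(i) there are $O(\log n)$ choices for its witness. This gives $O((\log n)^{b-1})$ functions $\omega_\psi$ in all, proving (\ref{goal}).
\end{proof}

By Lemma~\ref{couple} and Claims~\ref{win}--\ref{tame}, a $p$-random set $W\subseteq\Omega$ a.a.s.\ contains $\Omega_{\mathcal M}$ for some winning set $\mathcal M\subseteq\mathcal X$. Let $G_1$ consist of the pairs $xy$ with $x\neq y$ such that $(e,x,y)$ or $(e,y,x)$ lies in $W$ for some $e$. Then $G_1$ is a binomial random graph, independent of $G_0$, with edge probability at most $h^2p$. Each member of $\mathcal M$ is injective, maps $F_0$ into $G_0$, and maps the other edges of $F$ into $G_1$. This proves Lemma~\ref{game}. \qed

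\subsection{Proof of Theorem~\ref{jkvthm}(i)}
Let $F:=H$ and $d:=d^*(H)$, and choose $v$ with $s_d(v,H)=s(H)$. Put $\ell:=\lfloor n/(8h^2)\rfloor$ and $M:=(h-1)\ell$. For every $U\subseteq[n]$ with $|U|\geq\ell$, let $\mathfrak K$ contain the family of all stubs with image in $U$. A set of injections is winning if their images partition $[n]$. This is an $\eta$-game for some $\eta=\eta(h)>0$, so by Lemma~\ref{game} we only need a winning strategy.

Take an $(M,M)$-template with $Y\cup Z\subseteq[n]$. For each $y\in S$, Builder names $A_y$ and asks for a stub on unused vertices outside $Y\cup Z$. Afterwards $n-(3h+1)M$ vertices outside $Y\cup Z$ are unused. This number is at least $\ell$, and is congruent to $\ell$ modulo $h$. She then repeatedly names one of these vertices and asks for a stub on the others, until exactly $\ell$ remain.

Finally she names each of the last $\ell$ vertices in turn, asking for a stub on unused vertices of $Z$. This leaves an $M$-set $Z'\subseteq Z$. A perfect matching between $S$ and $Y\cup Z'$ tells her which vertex to select from each $A_y$, and the selected maps form a winning set. \qed

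\section{Proof of Theorem~\ref{mainthm}}\label{secproof}
Only part (i) remains. Let $\tau_0$ attain the minimum in the definition of $d$, and define $\sigma_0$ and $\beta$ as in Lemma~\ref{frac}. Since $0\leq\sigma_0<\sigma$, we have $1-\alpha<\beta\leq1/(r-1)$. Let $\tau^*$ and $v$ attain the maximum in the definition of $s$, and put $F:=H_{\tau^*}$.

Choose $\gamma>0$ small enough for Lemma~\ref{lattice} and such that $1-\alpha+4\gamma\leq\beta$. Then choose
$$1/C\ll\eta\ll1/k_1\ll\eps\ll\nu\ll\zeta\ll\rho\ll\gamma,1/h,1/r,$$
where $k_1$ is as in Lemma~\ref{reg}. Applying that lemma to $G$ gives a set $V_0$, clusters $V_1,\dots,V_k$ of size $L$, and a reduced graph $R$ with $\delta(R)\geq(\alpha-\gamma)k$. The choice of $\gamma$ has the following consequence.
\begin{itemize}
\item[$(\dagger)$] Any $r-1$ or fewer subsets of $[k]$, each of size at least $(\alpha-3\gamma)k$, have at least $\gamma k$ common elements.
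\end{itemize}
Put $\ell:=\lceil\nu L\rceil$ and $M:=\lceil\zeta L\rceil$. We begin by placing a template in each cluster.

\begin{claim}\label{setup}
For each $i\in[k]$ there are an $r$-clique $Q_i\ni i$ in $R$, a map $\tau_i:V(H)\to Q_i$, and an $(M,\ell_i)$-template with classes $S_i$ and $Y_i\cup Z_i\subseteq V_i$, such that:
\begin{itemize}
\item[(i)] $\tau_i(v)=i$ and $H_{\tau_i}=F$;
\item[(ii)] $\ell_j=\ell\cdot|\{(i,u):u\neq v,\ \tau_i(u)=j\}|\leq\rho M/4$ for all $j\in[k]$;
\item[(iii)] for $y\in S_i$ and $j\in Q_i\setminus\{i\}$, the vertices of $A_y$ have at least $(\rho/2)^{100}L$ common neighbours in $V_j$ in the graph $G$.
\end{itemize}
\end{claim}
\begin{proof}
Build the cliques in turn, extending $\{i\}$ one vertex at a time. Never add a vertex that already lies in at least $r/\gamma$ earlier cliques. There are fewer than $\gamma k$ such vertices, so $(\dagger)$ allows this. In the end each $j$ lies in at most $2r/\gamma$ cliques. Obtain $\tau_i$ by composing $\tau^*$ with a bijection $[r]\to Q_i$ that sends $\tau^*(v)$ to $i$. Then (i) holds. Defining $\ell_j$ as in (ii), we have $\ell_j\leq2rh\ell/\gamma\leq\rho M/4$.

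Now place the vertices of $Y_i\cup Z_i$ in $V_i$ one at a time. A new vertex affects at most $100r$ of the common neighbourhoods in (iii). We require it to be adjacent to at least a $\rho/2$ fraction of each. These neighbourhoods always have size at least $(\rho/2)^{100}L\geq\eps L$, so at most $100r\eps L+4M<L$ vertices of $V_i$ are excluded.
\end{proof}

Call $x\in V_i\setminus(Y_i\cup Z_i)$ \emph{typical} if it has at least $\rho M/2$ neighbours in $Z_j$ for every $j\in Q_i\setminus\{i\}$. Let $V^*$ be the set of vertices of $G$ that are neither typical nor in a template. By regularity, $V^*$ has at most $(r-1)\eps L$ vertices in each cluster. As it also contains $V_0$, we have $|V^*|\leq r\eps n$.

Let $\mathcal R$ be the set of maps $\tau:V(H)\to V(R)$ with $m(H_\tau)\leq\mu$. By Lemma~\ref{lattice}, every non-negative $\mathbf z\in\mathbb Z^k$ with $h\mid\|\mathbf z\|$ and $\|\mathbf z\|\leq hk^h$ can be written as
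\begin{equation}\label{comb}
\mathbf z=\sum_{\tau\in\mathcal R}b_\tau\ii(\tau)\qquad\text{with integers }|b_\tau|\leq D.
\end{equation}
Here the integer $D$ depends only on $H$, $\alpha$ and $k_1$, since there are finitely many choices of $R$ and $\mathbf z$.

An embedding $\phi$ of $H$ has \emph{type} $\tau$ if $\phi(u)\in V_{\tau(u)}$ for all $u$. Let $\Gamma$ and $\Gamma'$ be independent copies of $G_{n,p/2}$. It suffices to tile $G\cup\Gamma\cup\Gamma'$.

\begin{claim}\label{first}
A.a.s.\ $G\cup\Gamma$ contains:
\begin{itemize}
\item[(i)] a copy of $H$ of type $\tau$ inside $U_1\cup\dots\cup U_k$, for all $\tau:V(H)\to V(R)$ with $d^*(H_\tau)\leq d$ and all large sets $U_j\subseteq V_j$;
\item[(ii)] an $H$-tiling $\mathcal H_0$ on typical vertices, consisting of $2D$ copies of each type $\tau\in\mathcal R$.
\end{itemize}
\end{claim}
\begin{proof}
For (i), Lemma~\ref{count} gives $\eta n^h$ injections that lack only the edges of $H_\tau$. If $H_\tau$ has no edges we are done. Otherwise, by Lemma~\ref{janson}, $\Gamma$ completes none of them with probability at most $\exp(-c\eta^2Cn/2)$. There are at most $k^h2^n$ choices of $\tau$ and the sets $U_j$, so a union bound applies.

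For (ii), we need a bounded number of copies. Assign to them pairwise disjoint sets of typical vertices, each having $\Omega(n)$ vertices in every cluster, by partitioning the typical vertices at random. By Lemma~\ref{count}, for each $\tau\in\mathcal R$ there are $\eta n^h$ injections of type $\tau$ on typical vertices that lack only the edges of $H_\tau$. By Chebyshev's inequality we can fix the partition so that each of its sets contains $\Omega(n^h)$ of these, for every $\tau\in\mathcal R$. Now apply Lemma~\ref{janson}: either $H_\tau$ has no edges, or $0<m(H_\tau)\leq\mu$ and so $\Psi\to\infty$.
\end{proof}

Fix such a $\Gamma$. We define a game for $F$ and $v$. A set of injections $V(H)\to[n]$ is winning if their images are disjoint, each maps $E(H)\setminus E(F)$ into $E(G)$, and $G\cup\Gamma$ has an $H$-tiling covering exactly the vertices outside these images.

In each round Builder will choose a set $A$, an $r$-clique $Q$ in $R$, a map $\tau:V(H)\to Q$ with $H_\tau=F$, and large sets $U_j\subseteq V_j\setminus A$ for $j\in Q$. For $j\neq\tau(v)$, the set $U_j$ will be completely joined to $A$ in $G$. She names $A$ and the family of stubs $\psi$ that satisfy $\psi(u)\in U_{\tau(u)}$ for all $u\neq v$ and map $E(H-v)\setminus E(F)$ into $E(G)$. Then every $(x,\psi)$ with $x\in A$ is an injection mapping $E(H)\setminus E(F)$ into $E(G)$.

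There are at most $k^h2^n\leq2^{hn}$ such families, and each has size at least $\eta n^{h-1}$ by Lemma~\ref{count}. So this is an $\eta$-game. If some winning set consists of embeddings of $F$ in $\Gamma'$, then $G\cup\Gamma\cup\Gamma'$ has a perfect $H$-tiling. By Lemma~\ref{game}, the next claim therefore completes the proof.

\begin{claim}
Builder has a winning strategy.
\end{claim}
\begin{proof}
Call a vertex \emph{free} if it is typical and does not currently lie in a stub or a tile. Initially the tiles are those of $\mathcal H_0$.

\smallskip\noindent\emph{Step 1: stubs for the templates.}
For each $i\in[k]$ and $y\in S_i$, Builder plays a round with $A_y$, $Q_i$ and $\tau_i$. She lets $U_j$ be the set of free vertices of $V_j$, restricted to the common neighbourhood of $A_y$ if $j\neq i$. By Claim~\ref{setup}(ii) and the bound $\ell_j\leq 2rh\ell/\gamma$, these stubs use at most $6rhM/\gamma$ vertices of each cluster. So throughout this step, each cluster has at most
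$$r\eps L+4M+|V(\mathcal H_0)|+6rhM/\gamma\leq\sqrt\zeta L$$
vertices that are not free. By Claim~\ref{setup}(iii), the sets $U_j$ are large.

\smallskip\noindent\emph{Step 2: covering $V^*$.}
Builder plays one round with $A=\{x\}$ for each $x\in V^*$. Throughout this step at most $2\sqrt\zeta n$ vertices of $G$ are not free. So $x$ has at least $(\alpha-\gamma)n$ free neighbours, and at least $(\alpha-2\gamma)k$ clusters contain $\gamma L$ or more of them. By $(\dagger)$, some $r-1$ of these clusters form a clique in $R$, and this clique has at least $\gamma k$ common neighbours. Fewer than $\gamma k$ clusters have less than $\gamma L$ free vertices, so some common neighbour $i$ has at least $\gamma L$.

Let $Q$ be the resulting $r$-clique, and choose $\tau:V(H)\to Q$ with $H_\tau=F$ and $\tau(v)=i$. Builder lets $U_i$ be the set of free vertices of $V_i$. For $j\in Q\setminus\{i\}$, she lets $U_j$ be the set of free neighbours of $x$ in $V_j$. She only ever uses sets of size at least $\gamma L$, so every cluster keeps at least $\gamma L-h\geq\ell$ free vertices.

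\smallskip\noindent\emph{Step 3: leaving exactly $\ell$ free vertices in each cluster.}
No rounds are played in this step. Let $\mathbf f$ list the numbers of free vertices in the clusters, let $\mathbf 1$ be the all-ones vector, and put
$$\mathbf w:=\mathbf f-\ell\mathbf 1+D\sum_{\tau\in\mathcal R}\ii(\tau).$$
Then $0\leq w_i\leq L$ for all $i$, and $\|\mathbf w\|\geq(1-\gamma)kL$. The vertices outside any neighbourhood in $R$ thus have weight at most $(1-\alpha+\gamma)kL<\beta\|\mathbf w\|$. By Lemma~\ref{frac}, $\mathbf w=\sum_\tau x_\tau\ii(\tau)$ with all $x_\tau\geq0$, where the sum is over maps with $d^*(H_\tau)=d$. Let
$$\mathbf z:=\mathbf w-\sum_\tau\lfloor x_\tau\rfloor\ii(\tau).$$
This is a non-negative integer vector with $\|\mathbf z\|\leq hk^h$.

Since $\sum_j\ell_j=k\ell(h-1)$, the templates occupy $3Mk+k\ell(h-1)$ vertices. The stubs from Step~1 occupy $3Mk(h-1)$ vertices, and Step~2 accounts for $h|V^*|$ more. As $h$ divides both $n$ and $|V(\mathcal H_0)|$, we get $\|\mathbf f\|\equiv k\ell\pmod h$. So $h$ divides $\|\mathbf z\|$, and we can write $\mathbf z$ as in (\ref{comb}).

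For each $\tau\in\mathcal R$, delete $D-b_\tau$ of the $2D$ tiles of type $\tau$ from $\mathcal H_0$, making their vertices free. The numbers of free vertices are now given by
$$\mathbf f+\sum_{\tau\in\mathcal R}(D-b_\tau)\ii(\tau)=\mathbf w+\ell\mathbf 1-\mathbf z=\ell\mathbf 1+\sum_\tau\lfloor x_\tau\rfloor\ii(\tau).$$
Subsets of clusters of size $\ell$ are large. So by Claim~\ref{first}(i) we can greedily add $\lfloor x_\tau\rfloor$ tiles of each type $\tau$, lying in $G\cup\Gamma$ and using free vertices. Exactly $\ell$ free vertices then remain in each cluster.

\smallskip\noindent\emph{Step 4: absorption.}
For each $i\in[k]$ and each remaining free vertex $x\in V_i$, Builder plays a round with $\{x\}$, $Q_i$ and $\tau_i$. She lets $U_j$ be the set of vertices of $Z_j$ not yet in a stub, restricted to $N_G(x)$ if $j\neq i$. By Claim~\ref{setup}(ii), these rounds use exactly $\ell_j$ vertices of $Z_j$ in total. As $x$ is typical, we always have $|U_j|\geq\rho M/2-\ell_j\geq\rho M/4$, so $U_j$ is large.

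An $M$-set $Z_i'\subseteq Z_i$ now remains for each $i$. Builder takes a perfect matching between $S_i$ and $Y_i\cup Z_i'$ in the template. From the round played for $y\in S_i$ she selects the partner of $y$, and in every other round she has only one option. The images of the selected maps, together with the tiles present after Step~3, partition $[n]$. Hence the selected maps form a winning set.
\end{proof}

\end{document}
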